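\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}

\begin{document}

\title[Hyperbolic Manifolds Without Universally Tight Structures]{Hyperbolic 3-Manifolds Without Universally Tight Contact Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that infinitely many closed oriented hyperbolic 3-manifolds carry no universally tight positive contact structure. The examples are surgeries on genus one fibred knots, and the proof uses convex surfaces in finite covers.
\end{abstract}
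\maketitle

\section{Introduction}

A contact structure is \emph{universally tight} if its lift to the universal cover is tight. Such structures arise by perturbing taut foliations \cite{ET,Bowden,KR}, and so they exist on every closed oriented irreducible 3-manifold with positive first Betti number \cite{Gabai}. They also exist on every irreducible toroidal manifold \cite{Colin}. Among irreducible manifolds, this leaves the small Seifert fibred spaces and the hyperbolic rational homology spheres. (All contact structures in this paper are positive and co-oriented.)

Some Seifert fibred spaces have no tight contact structure at all \cite{EH:nonexistence,LS}. For hyperbolic manifolds, the existence of tight, and of universally tight, contact structures is a long-standing problem; see \cite{HKM:hyperbolic}. Two neighbouring problems have negative answers: Roberts, Shareshian and Stein \cite{RSS} found hyperbolic manifolds with no Reebless foliation, and Kaloti and Tosun \cite{KT} found some with no fillable contact structure.

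The closest earlier results are the classifications of tight contact structures on families of surgeries on the figure-eight knot, by Conway and Min \cite{CM}, and on the Whitehead link, by Min and Nonino \cite{MN}. Both papers show that many of the structures they find become overtwisted in a finite cover. We know of no earlier hyperbolic manifold on which this was shown to happen to every contact structure. We prove that it does so for an open set of surgery slopes:

\begin{thm}\label{main}
Let $K$ be a genus one fibred knot in a closed oriented 3-manifold $Y$, whose monodromy is pseudo-Anosov with fractional Dehn twist coefficient $-1/2$. Let $x<-2$ be irrational. For every rational $r$ close enough to $x$, the result $Y_r$ of $r$-surgery on $K$ is hyperbolic, and every contact structure on $Y_r$ has an overtwisted finite cover.
\end{thm}

Every once-punctured torus bundle whose monodromy has trace less than $-2$ is the exterior of such a knot. The order of $H_1(Y_r)$ is unbounded as $r\to x$, and Hofer \cite{Hofer} showed that Reeb flows of closed overtwisted manifolds have contractible periodic orbits. Hence:

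\begin{cor}
There are infinitely many closed oriented hyperbolic 3-manifolds with no universally tight contact structure. On each of them, every Reeb vector field has a contractible periodic orbit.
\end{cor}

\begin{remark}
For concrete examples, take the Whitehead link for which $+1$-surgery on one component turns the other into a right-handed trefoil. After $m$-surgery on one component, with $m\geq5$ an integer, the other is a genus one fibred knot with trace $2-m$ and coefficient $1/2$. Theorem~\ref{main} applies to the dual knot of its $+1$-surgery. It shows that $(m,r)$-surgery on the link has no universally tight contact structure when $r$ is close to an irrational number in $(1,2)$.
\end{remark}

\begin{remark}
The interval in Theorem~\ref{main} cannot be enlarged. If $r>-2$ is at distance at least $2$ from the slope $-2$, then $Y_r$ has a universally tight contact structure. This follows from \cite{Roberts} when $r>-1$, and from \cite{HKM:rv2}, applied in a cyclic cover, when $r\leq-1$. The latter argument also shows that our examples do carry universally tight structures once their orientation is reversed.
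\end{remark}

The proof adapts the method by which Conway \cite{Conway} showed that positive contact surgeries on Legendrian figure-eight knots are overtwisted. He reduces all of these surgeries to the knot exterior with one boundary slope. He then normalises the dividing curves of a fibre by swinging it around the fibration (a technique of Etnyre and Honda \cite{EH:knots}), uses compressing discs in the complementary handlebody, and finds that an invariant takes two incompatible values.

Conway's slope, the meridian, is the degeneracy slope of the figure-eight knot. We likewise reduce to the degeneracy slope, which here is $-2$. His two cases, one modelled on an open book and one on a torus bundle, both reappear, and in the second a relative Euler class takes the place of the Heegaard Floer invariant. The new ingredient is Lemma~\ref{caps}: in a finite cover, the surgery solid torus lets us close up dividing arcs of the fibre that cannot be closed up downstairs. Thickening the surgery torus by means of the fibre is also the approach of \cite{CM,MN}, and the principle that opposite signs give overtwisted covers comes from Honda's work on thickened tori \cite{Honda1}.

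We do not decide whether every hyperbolic manifold has a tight contact structure, and our argument depends on the orientation. This suggests:

\begin{question}
Is there a closed hyperbolic 3-manifold that has no universally tight contact structure with either orientation?
\end{question}

\section{Contact Geometric Background}

We collect the results that we will need, assuming familiarity with convex surfaces as in \cite{Giroux,Honda1}. Throughout, $K$ is as in Theorem~\ref{main}, $M$ is its exterior, and $\Sigma$ is its fibre.

\subsection{Farey Graph}\label{sec:farey}

Slopes on $\bd M$ are written as surgery coefficients, so that $\bd\Sigma$ has slope $0$. We write $\Delta$ for the distance between slopes. The edges of the Farey graph join slopes at distance $1$, and no two edges cross.

We model $\Sigma$ as the torus $\R^2/\Z^2$ blown up at the origin, so that $\bd\Sigma$ is the circle of rays. An essential arc or non-separating curve in $\Sigma$ is isotopic to a straight one, and so has a \emph{direction}, which is a primitive vector up to sign. Write $a\cdot b$ for the determinant of two vectors. A straight closed curve of direction $\gamma$ meets a straight arc or curve of direction $a$ in $|\gamma\cdot a|$ points. Directions are the vertices of a second Farey graph, in which $a$ and $b$ are \emph{neighbours} if $|a\cdot b|=1$.

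The infinite cyclic cover of $M$ is $\Sigma\times\R$, with deck transformation $\tau(y,t)=(f(y),t+1)$. Our hypothesis on $K$ says that $f$ is induced by $-A$, where $A\in SL_2(\Z)$ has trace greater than $2$, and that the curves on $\bd M$ swept out by the eigenrays of $A$ have slope $-2$. We will use two properties of $A$.

\begin{enumerate}
\item[(A1)] Given finitely many directions $a$, every direction $\gamma$ close enough to the expanding eigenline satisfies $|\gamma\cdot Aa|<|\gamma\cdot a|$ for all of them.
\item[(A2)] Fix a Farey edge $\{a_*,b_*\}$ that separates the two eigenlines. Any path in the Farey graph from a direction $a$ to $Aa$ has a vertex that some power of $A$ takes to $a_*$ or $b_*$.
\end{enumerate}
The second holds because the translates of the path form a bi-infinite path that runs from one eigenline to the other.

\subsection{Convex Surfaces}\label{sec:convex}

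A convex surface $S$ has dividing set $\Gamma_S$ and regions $S_\pm$; its boundary is always Legendrian. We use the Legendrian realisation principle without comment. By Giroux's criterion, a convex surface other than a sphere in a tight manifold has no closed dividing curve that bounds a disc.

The Euler number of $\xi$ over $S$, relative to the tangent field of $\bd S$, is $e(S)=\chi(S_+)-\chi(S_-)$ \cite{Kanda}. In particular, a convex disc $D$ in a tight manifold satisfies
\begin{equation}\label{eq:disc}
|e(D)|\leq\tfrac12|\bd D\cap\Gamma_D|-1.
\end{equation}

If convex surfaces $S$ and $S'$ meet along a Legendrian curve, then the points of $\Gamma_S$ and $\Gamma_{S'}$ alternate along it. Thus a boundary-parallel arc of $\Gamma_{S'}$ that cuts off a half-disc \emph{straddles} one point of $\Gamma_S$. Unless $S'$ is a disc with connected dividing set, such an arc yields a bypass for $S$, attached along the arc through that point and its two neighbours. The Imbalance Principle says that a convex annulus has such an arc on the side where it has more dividing endpoints.

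Suppose that the attaching arc of a bypass meets strands $e_1,e_2,e_3$ of $\Gamma_S$, in this order, cutting each into two halves. Attaching the bypass joins the halves of $e_1$ and $e_2$ on one side of the arc, joins the halves of $e_2$ and $e_3$ on the other side, and joins the two remaining halves. If the attaching arc lies in a closed curve $\gamma$, then the geometric intersection number of $\gamma$ with the dividing set drops.

\begin{thm}[Honda \cite{Honda1}]\label{torus}
Attach a bypass to a convex torus along a ruling curve. If there are more than two dividing curves, then their number drops by two and their slope is unchanged. If there are two, then there are still two, and the new slope is the Farey neighbour of the old one that is closest to the ruling slope, on the side determined by the bypass.
\end{thm}

The existence of a bypass on a given side of $S$ depends only on the isotopy class of its attaching arc among attaching arcs. Two bypasses along the same arc, on opposite sides of $S$, together form an overtwisted disc. See \cite{Honda1,Honda:gluing} for all of the above.

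\subsection{Solid Tori}

\begin{thm}[Honda \cite{Honda1,Honda:gluing}; see also \cite{HKM:sutured}]\label{solid}
Consider tight contact structures on $D^2\times S^1$ having convex boundary with $2k$ dividing curves parallel to the $S^1$ factor. Up to isotopy, they correspond bijectively to systems of $k$ disjoint chords on $D^2$, by taking the dividing set of a convex meridian disc. Each is isotopic to an $S^1$-invariant structure.
\end{thm}

\subsection{Open Books}

\begin{thm}[Honda--Kazez--Mati\'c \cite{HKM:rv1}]\label{rv}
An open book with connected binding and pseudo-Anosov monodromy whose fractional Dehn twist coefficient is negative supports an overtwisted contact structure.
\end{thm}

\begin{thm}[Etnyre--Van Horn-Morris \cite{EV}]\label{evhm}
Let $\xi$ be a tight contact structure with no Giroux torsion on a closed 3-manifold. If the binding of an open book with page $\Sigma$ is isotopic to a transverse link with $sl=-\chi(\Sigma)$, then that open book supports $\xi$, up to isotopy.
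\end{thm}

\subsection{Finite Covers}

\begin{thm}[Thurston \cite{Thurston}, Hamilton \cite{Hamilton}]\label{covers}
Let $G$ be a finite set of non-trivial elements of $\pi_1(M)$. For all but finitely many $r$, the manifold $Y_r$ is hyperbolic and has the following property. For each $k\geq1$, it has a finite regular cover in whose deck group the elements of $G$ are non-trivial, and the core of the surgery torus has order divisible by $k$.
\end{thm}

Indeed, by the hyperbolic Dehn surgery theorem, for all but finitely many $r$ the core $c$ is a closed geodesic and the elements of $G$ survive in $\pi_1(Y_r)$. Cyclic subgroups of $\pi_1(Y_r)$ are separable, so some finite quotient separates $G$ from the identity and separates $c,\dots,c^{k-1}$ from $\langle c^k\rangle$.

\section{Surgeries on Genus One Fibred Knots}

Fix an irrational $x<-2$, and write $r=-p/q$ in lowest terms with $p,q>0$. We say that a statement holds \emph{for $r$ near $x$} if it holds for all rational $r$ in a neighbourhood of $x$ that depends only on $K$ and $x$. Note that $p$ and $q$ tend to infinity as $r\to x$. Throughout this section, we suppose that $\xi$ is a contact structure on $Y_r$ all of whose finite covers are tight, and we work towards a contradiction.

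By a \emph{neighbourhood of slope $s$}, where $r<s\leq0$, we mean a solid torus $V\subset Y_r$ that is isotopic to the surgery torus and has convex boundary with two dividing curves of slope $s$. We identify its exterior with $M$. Standard neighbourhoods of sufficiently stabilised Legendrian cores have slopes in $(r,-2)$.

When $s<0$, we write $s=-n/m$ in lowest terms with $n,m>0$, and put $\bd V$ in standard form with ruling curves of slope $0$. A \emph{fibre} is then a convex surface in $M$, isotopic to $\Sigma$, whose boundary is a ruling curve. It has $n$ dividing arcs, whose endpoints lie on the Legendrian divides of $\bd V$. We use the same word for lifts to $\Sigma\times\R$.

We say that $V$ \emph{thickens} if $M$ contains a bypass attached along a ruling curve. By Theorem~\ref{torus}, this gives a larger neighbourhood, whose slope is the largest Farey neighbour of $s$ in $(s,0]$. This decreases $n$. As Farey edges do not cross, successive thickenings can leave $(r,-2)$ only by passing through the slopes $-2$, $-1$ and $0$, in this order. We will show that the process can neither stop early nor reach $0$.

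Suppose that $V$ does not thicken. Then no fibre has a boundary-parallel dividing arc. So the arcs of a fibre form at most three parallel families, with pairwise neighbouring directions. Closed dividing curves occur only when there is one family, and are parallel to it. Besides the rectangles between parallel arcs, the regions are annuli (one family), an octagon (two families), or two hexagons (three families). In the last case the sizes of the three families have the same parity.

Let $\widehat Y\to Y_r$ be the $p$-fold cyclic cover given by intersection with $\Sigma$ modulo $p$.

\begin{prop}\label{slope0}
For $r$ near $x$, there is no neighbourhood of slope $0$.
\end{prop}
\begin{proof}
The surgery torus lifts to a single solid torus in $\widehat Y$, whose meridian meets the boundary of each lift of $\Sigma$ once. Its core is therefore the binding of an open book with page $\Sigma$. The monodromy is the $p$th power of that of $K$, composed with $q$ right-handed boundary twists. Its fractional Dehn twist coefficient is $q-p/2<0$, so by Theorem~\ref{rv} this open book supports an overtwisted structure.

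If $V$ has slope $0$, then a Legendrian divide on $\bd V$ lifts to a Legendrian knot that is isotopic to the binding and has $tb=0$. Its rotation number is odd. So for one of the two co-orientations of $\xi$, its positive transverse push-off has $sl\geq1$, and then $sl=1=-\chi(\Sigma)$ by the Bennequin inequality. The lift of $\xi$ is tight and $\widehat Y$ is hyperbolic, so there is no Giroux torsion. By Theorem~\ref{evhm}, the open book supports this tight structure, which is a contradiction.
\end{proof}

\subsection*{Closing Up Dividing Arcs}

Let $V$ be a neighbourhood of slope $s<0$, and put $k=\Delta(r,s)$. Call a finite regular cover of $Y_r$ \emph{suitable} if it factors through $\widehat Y$ and the core of $V$ has order divisible by $k$ in the deck group. Suitable covers exist for $r$ near $x$, by Theorem~\ref{covers}. A \emph{positive interval} of a convex surface $S$ is a component of $\bd S\cap S_+$.

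\begin{lem}\label{caps}
After possibly reversing the co-orientation of $\xi$, the following holds. Let $F'$ be a component of the preimage of a fibre in a suitable cover, and let $I_1,\dots,I_j$ be positive intervals of $F'$, with $j<k$. Then we can add collars to $F'$, lying in the preimage of $V$, to get a convex surface in which each $I_i$ is capped off: a dividing arc in the collar joins the ends of $I_i$ and bounds a positive half-disc with it.
\end{lem}
\begin{proof}
The $k$-fold cyclic cover of $V$ is tight, since it is covered by a solid torus in a suitable cover of $Y_r$. It has $2k$ longitudinal dividing curves, so it is described by a system of chords as in Theorem~\ref{solid}. Some chord is outermost, and straddles a lift of a dividing curve $g$ of $\bd V$. The deck group preserves the system of chords, and permutes the $k$ lifts of $g$ transitively. Hence there are $k$ outermost chords, one straddling each lift of $g$. The same description applies to each component $V'=D^2\times S^1$ of the preimage of $V$ in a suitable cover.

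The intervals into which the dividing set of a fibre cuts its boundary cross the two dividing curves of $\bd V$ alternately. Co-orient $\xi$ so that the positive intervals are those that cross $g$. Then each $I_i$ selects a chord in some $V'$.

In each $V'$, choose a collar $C$ of $\bd D^2$ that contains the selected chords and meets every other chord in two spanning arcs. There is at least one other chord, since $j<k$. Put the inner boundary of $C\times S^1$ in standard form, with ruling curves parallel to $\bd F'$. The components of $\bd F'$ on $\bd V'$ are transverse to the $S^1$-orbits, so they extend across $C\times S^1$ to disjoint annuli transverse to the orbits. These annuli are convex, because the $S^1$-action preserves the contact structure, and their dividing sets are the preimages of the chords. They are the required collars.
\end{proof}

From now on, whenever we study a given $V$, we co-orient $\xi$ as in Lemma~\ref{caps}.

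\begin{lem}\label{nodiscs}
If $V$ does not thicken and $k\geq5$, then no fibre has a positive disc region. In particular, $n\leq2$.
\end{lem}
\begin{proof}
A positive disc region is a rectangle, hexagon or octagon, so it has at most four positive intervals. Lift it to a suitable cover, and cap these off by Lemma~\ref{caps}. This gives a closed dividing curve that bounds a disc, contradicting Giroux's criterion.

Suppose that $n\geq3$. If there is one family of arcs, then there are two adjacent rectangles, and one of them is positive. Otherwise, every region is a disc.
\end{proof}

\subsection*{Reaching the Degeneracy Slope}

Lemma~\ref{nodiscs} says nothing when $s$ is close to $r$ in the Farey graph. To exclude this case, we restrict the slopes of neighbourhoods that do not thicken. The paths in the next proof resemble those by which Floyd and Hatcher \cite{FH} describe incompressible surfaces in $M$.

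\begin{lem}\label{slopes}
There is a constant $C$, depending only on $A$, with the following property. If a neighbourhood of slope $-n/m$ with $n\geq8$ does not thicken, then $4m\equiv j\pmod n$ for some $|j|\leq C$.
\end{lem}
\begin{proof}
The Legendrian divides lift to $2n$ lines in $\bd\Sigma\times\R$, which we label cyclically by $\Z/2n$. Suppose that a fibre $F\subset\Sigma\times\R$ has a dividing arc of direction $a$. Let $\sigma(F,a)\in\Z/n$ be the sum of the labels of its endpoints; parallel arcs give the same sum. As $\tau$ shifts labels by $\pm2m$, we have
\begin{equation}\label{eq:shift}
\sigma(\tau F,Aa)=\sigma(F,a)\pm4m.
\end{equation}
Suppose that $F$ has families of directions $a,b,c$ and sizes $w_a,w_b,w_c$. Their endpoints form three consecutive blocks, repeated twice around $\bd F$. The sums for two consecutive blocks differ by their total size, so
\begin{equation}\label{eq:blocks}
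\sigma(F,a)-\sigma(F,b)=\pm(w_a+w_b)=\mp w_c.
\end{equation}
Say that $F$ is \emph{dominated} by $a$ if at least $n-2$ of its arcs have direction $a$.

\smallskip
(1) \emph{Suppose that $F$ is not dominated and has a bypass along a straight closed curve $\gamma$. Then $F$ has families of sizes $w_a,w_b\geq3$ and $w_c=1$. After possibly exchanging $a$ and $b$, the bypass replaces two arcs of direction $a$ by two of direction $b$, and $|\gamma\cdot b|<|\gamma\cdot a|$.}

Since $F$ has at least two families, it has no closed dividing curves. Let $e_1,e_2,e_3$ be the arcs met by the attaching arc. Suppose that $e_2$ is not alone in its family. Then the attaching arc crosses a rectangle, say between $e_1$ and $e_2$. If $e_3=e_1$, then this family has just two arcs, and both lie on the boundary of one non-rectangular region. This region must be an octagon, so the other family has $n-2$ arcs, contrary to assumption. Thus the three arcs are distinct, and the bypass joins half of $e_1$ to half of $e_2$ to form a boundary-parallel arc. This is impossible.

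So $e_2$ is alone in its family. As $F$ is not dominated, there are two other families, of odd sizes at least $3$. The arc $e_2$ is the diagonal of the quadrilateral formed by the two hexagons, and $e_1$ and $e_3$ are distinct arcs forming two of its sides. If these sides are adjacent, then the bypass creates a boundary-parallel arc at their common corner. So they are opposite, say of direction $a$. The bypass then either creates boundary-parallel arcs, or replaces $e_1,e_2,e_3$ by two arcs of direction $b$ and a new copy of the diagonal. The inequality holds because the intersection number with $\gamma$ drops.

\smallskip
(2) \emph{Some fibre is dominated.}

Take any fibre $F$, and choose $\gamma$ as in (A1) for the directions of its arcs. If $F$ is not dominated, then the Imbalance Principle, applied to the annulus $\gamma\times I$ between $F$ and $\tau F$, gives a bypass along $\gamma$. By (1), attaching it does not change the directions, so we can repeat with the same $\gamma$. The intersection number with $\gamma$ drops each time, so we reach a dominated fibre.

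\smallskip
(3) \emph{Let $F_0$ be dominated by $a$, and put $t=Aa$. Between $F_0$ and $\tau F_0$ there is a fibre $F$ dominated by $t$, with $\sigma(F,t)-\sigma(F_0,a)\equiv j$ for some $|j|\leq|t\cdot a|$. Moreover, there is a Farey path from $a$ to $t$, each of whose vertices dominates some fibre.}

A closed curve of direction $t$ meets the dividing set of $\tau F_0$ at most twice. Starting from $F_0$, as long as it meets that of the current fibre more than twice, we attach a bypass along it, found on an annulus running to $\tau F_0$. This ends at a fibre $F$ dominated by $t$.

A bypass alters at most three arcs. So if a fibre in this sequence is dominated by $b$, then the next one keeps at least $n-5\geq3$ of its arcs of direction $b$, and has the same $\sigma(\,\cdot\,,b)$. If that fibre is dominated, then it is dominated by $b$. Otherwise, by (1), it begins a run of fibres with two large families, of directions $b$ and $b'$, and one further arc. Along the run, arcs pass steadily to whichever of $b$ and $b'$ has smaller intersection with $t$, until that direction dominates. Some arc of each large family survives each step, so $\sigma(\,\cdot\,,b)$ and $\sigma(\,\cdot\,,b')$ are constant, and they differ by $\pm1$ by \eqref{eq:blocks}.

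Thus each change of dominant direction is to a neighbour, decreases the intersection with $t$, and changes $\sigma$ by $\pm1$. There are at most $|t\cdot a|$ such changes.

\smallskip
(4) \emph{We have $\sigma(\tau F_0,t)-\sigma(F,t)\equiv j$ for some $|j|\leq5$.}

Let $H\cong\Sigma\times I$ be the handlebody between $F$ and $\tau F_0$, with its edges rounded. Its dividing set crosses the annulus $\bd\Sigma\times I$ in $2n$ arcs, which join the label $i$ below to the label $i+\rho$ above, where $\rho=\pm1$ is a fixed sign.

Choose an arc running along a rectangle of direction $t$ in $F$, and another such arc in $\tau F_0$. Together with two arcs across the annulus, they bound a compressing disc $D$. Let $h_1$ and $h_2$ be the signed numbers of dividing arcs that these two \emph{sides} cross, in minimal position. With suitable signs,
\[h_1+h_2\equiv\sigma(\tau F_0,t)-\sigma(F,t)-2\rho\pmod n.\]
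Moving to the next rectangle of $F$ changes $(h_1,h_2)$ by $\pm(1,-1)$. There are at least five rectangles, so we can arrange that $|h_1-h_2|\geq4$. If $|h_1+h_2|\geq4$ as well, then $|h_1|$ and $|h_2|$ differ by at least $4$.

Suppose that this is so, and make $D$ convex. An outermost arc of $\Gamma_D$ straddles one of the $|h_1|+|h_2|$ points of $\bd D\cap\Gamma_{\bd H}$. If this point is not the first or last on its side, then the resulting bypass is attached within $\bd\Sigma\times I$, along an arc isotopic to part of a ruling curve, and so $V$ thickens. Two consecutive points cannot both be straddled, so $\Gamma_D$ has at most two outermost arcs. Hence all of its arcs are parallel, and the two straddled points are opposite one another on $\bd D$. This forces $|h_1|$ and $|h_2|$ to differ by at most $2$, a contradiction. So $|h_1+h_2|\leq3$, which proves (4).

\smallskip
By (2), (3) and (A2), we can choose $F_0$ to be dominated by $a_*$ or $b_*$. The lemma now follows from (3), (4) and \eqref{eq:shift}, with $C=5+\max(|a_*\cdot Aa_*|,|b_*\cdot Ab_*|)$.
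\end{proof}

\begin{prop}\label{below}
For $r$ near $x$, every neighbourhood with slope in $(r,-2)$ thickens.
\end{prop}
\begin{proof}
Let $E$ be the set of slopes $-n/m<-2$ such that $n\leq7$ or $4m/n$ is within $C/n$ of an integer. If a sequence of distinct elements of $E$ converges to a real number $y$, then $n\to\infty$ along it, so $4/y$ is an integer. Thus the irrational number $x$ has distance $2\eta>0$ from $E$.

Suppose that $V$ has slope $s=-n/m\in(r,-2)$ and does not thicken. Then $s\in E$, by Lemma~\ref{slopes}. If $|r-x|<\eta$, then $\Delta(r,s)=qm|r-s|\geq q\eta$, which is at least $5$ for $r$ near $x$. By Lemma~\ref{nodiscs}, $n\leq2$. But $s<-2$ implies that $n\geq3$.
\end{proof}

\subsection*{Passing the Degeneracy Slope}

\begin{prop}\label{at}
For $r$ near $x$, every neighbourhood $V_0$ of slope $-2$ thickens, and so does the resulting neighbourhood of slope $-1$.
\end{prop}
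\begin{proof}[Sketch of Proof]
Assuming otherwise, we cut $M$ into layers across which the direction of the dividing curves moves by one Farey edge (Lemma~\ref{chain}). If two consecutive layers had opposite signs, then a finite cover would be overtwisted (Lemma~\ref{signs}). This determines a relative Euler class, which turns out to be as large as possible on certain annuli, because the monodromy has negative trace (Lemma~\ref{euler}). But a compressing disc shows that it is smaller (Lemma~\ref{bound}).
\end{proof}

For the next four lemmas, suppose that Proposition~\ref{at} fails, and let $V$ be whichever of its two neighbourhoods does not thicken. So either $V=V_0$ and $n=2$, or $V\supset V_0$ and $n=1$. The distance $k$ is $p-2q$ or $p-q$, and so tends to infinity as $r\to x$.

The dividing arcs and closed curves of a fibre now all have the same direction, which we call the direction of the fibre. Their total number is even, and we call the fibre \emph{reduced} if it is two.

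\begin{lem}\label{chain}
There are disjoint reduced fibres $F_j\subset\Sigma\times\R$, for $j\in\Z$, in increasing order, and an integer $\ell\geq1$, such that $F_{j+\ell}=\tau F_j$ and the directions $a_j$ and $a_{j+1}$ are neighbours for all $j$. We can arrange that $a_0,\dots,a_\ell$ lie in a finite set depending only on $A$.
\end{lem}
\begin{proof}
Fill in the boundary of a fibre by a disc with $n$ chords, so that each dividing arc closes up to an essential curve on the torus. A bypass along a straight curve changes this multicurve as in Theorem~\ref{torus}. The new fibre again has only parallel essential arcs, so its direction and its number of dividing components are those of the new multicurve.

By (A1) and the Imbalance Principle, every fibre has a bypass along a straight curve. Hence a fibre with the fewest dividing components is reduced. Call it $F_0$, let $a_0$ be its direction, and put $t=Aa_0$.

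Suppose that $F_j$ has been constructed below $\tau F_0$, and that $|t\cdot a_j|\geq2$. The annulus of direction $t$ between these fibres gives a bypass for $F_j$. Attaching it produces a reduced fibre $F_{j+1}$, whose direction is a neighbour of $a_j$ with $1\leq|t\cdot a_{j+1}|<|t\cdot a_j|$. Once $|t\cdot a_j|=1$, we put $\ell=j+1$ and $F_\ell=\tau F_0$, and extend the sequence periodically.

By (A2), some $F_j$ has direction $a_*$ or $b_*$. Repeat the construction starting from that fibre. There are then at most $|t\cdot a_0|$ steps, and at each step at most two neighbours of $a_j$ have smaller intersection with $t$. So only finitely many directions can occur.
\end{proof}

Consider a convex annulus of direction $a_{j+1}$ between $F_j$ and $F_{j+1}$. Its dividing set has two endpoints on $F_j$ and none on $F_{j+1}$. So it has one arc, which cuts off a half-disc, and its other regions are annuli. This arc straddles a point on one of the two dividing components of $F_j$, which we call $g_j^+$. In the same way, a convex annulus of direction $a_{j-1}$ between $F_{j-1}$ and $F_j$ picks out a dividing component $g_j^-$ of $F_j$. We choose all of these annuli equivariantly under $\tau$.

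\begin{lem}\label{signs}
For $r$ near $x$, we have $g_j^+\neq g_j^-$ for every $j$.
\end{lem}
\begin{proof}
Suppose that $g_j^+=g_j^-=g$, where $0\leq j<\ell$, and write $F=F_j$. If $n=1$, then both regions of $F$ are annuli. If $n=2$, then they are a rectangle and an annulus, and the rectangle is negative by Lemma~\ref{nodiscs}. In both cases, the positive region is an annulus.

In the universal cover of $F$, let $\beta^\pm$ be an arc in a lift of the closed curve of direction $a_{j\pm1}$, which meets the dividing set in its endpoints and in one interior point, lying over $g$. One half of $\beta^\pm$ crosses a negative region, and the other half crosses a positive region.

Any two arcs that cross the negative region of $F$ from one dividing component to the other are homotopic through such arcs. So we can choose $\beta^+$ and $\beta^-$ with their negative halves lying in the same region and joining the same two components of the lifted dividing set. Their positive halves then start on the same component and cross the same strip, which covers the positive annulus. The far edge of this strip is either a lift of a closed dividing curve, or a chain of dividing arcs separated by positive intervals. Thus the only obstruction to sliding $\beta^+$ onto $\beta^-$ is the set of positive intervals between their far endpoints. Let $N$ be the number of these. Let $Z$ be a compact disc that contains these intervals, both arcs, and the parts of the two regions between the arcs.

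By Lemma~\ref{chain}, there are only finitely many possibilities for this configuration, independently of $r$ and $\xi$. So $N$ is bounded, and the non-trivial elements of $\pi_1(\Sigma)$ that fail to move $Z$ off itself lie in a fixed finite set. Hence, for $r$ near $x$, we have $k>N$, and Theorem~\ref{covers} gives a suitable cover in which $Z$ embeds in a lift $F'$ of $F$.

The two annuli that define $g_j^\pm$ lift to annuli on opposite sides of $F'$. These are disjoint away from $F'$, because the cover factors through $\widehat Y$ and $p\geq3$. The lifts of their boundary-parallel arcs give a bypass along $\beta^+$ on one side of $F'$, and a bypass along $\beta^-$ on the other. Now cap off the $N$ intervals, using Lemma~\ref{caps}. On the enlarged surface, $\beta^+$ and $\beta^-$ are isotopic attaching arcs. So the cover is overtwisted, a contradiction.
\end{proof}

Orient the dividing set of $F_j$ as the boundary of the positive region, and let $v_j=\pm a_j\in\Z^2$ be the class of $g_j^+$. By Lemma~\ref{signs}, the class of $g_j^-$ is $-v_j$. The map $\tau$ preserves the co-orientation of $\xi$ and acts on $\Z^2$ by $-A$, so
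\begin{equation}\label{eq:flip}
v_\ell=-Av_0.
\end{equation}

\begin{lem}\label{euler}
Let $B$ be a convex annulus between $F_0$ and $F_\ell$ whose boundary curves are straight, of direction $\gamma$. Then $|e(B)|=|\gamma\cdot(v_0+Av_0)|$.
\end{lem}
\begin{proof}
By filling in its boundary as in Lemma~\ref{chain}, we identify a neighbourhood of $F_j$ with part of a neighbourhood of a convex torus. So $\xi|_{F_j}$ has a non-vanishing section that is homotopic to the tangent field along every straight Legendrian curve \cite[Section~4.2]{Honda1}. Let $e_j(\gamma)$ be the Euler number of $\xi$, relative to these sections, over an annulus $\gamma\times I$ between $F_j$ and $F_{j+1}$. This is linear in $\gamma\in H_1(\Sigma)$, and $e(B)=e_0(\gamma)+\dots+e_{\ell-1}(\gamma)$.

For the two annuli chosen between $F_j$ and $F_{j+1}$, the Euler number is the sign of the half-disc. At a point where $\gamma$ crosses a dividing curve of a fibre, the sign of the adjacent region of $\gamma\times I$ is the sign of that crossing, times a universal sign $\kappa$. This is so whether the annulus lies above or below the fibre. Hence
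\[e_j(a_{j+1})=\kappa\,a_{j+1}\cdot v_j\qquad\text{and}\qquad e_j(a_j)=-\kappa\,a_j\cdot v_{j+1}.\]
Since $a_j$ and $a_{j+1}$ form a basis, it follows that $e_j(\gamma)=\kappa\,\gamma\cdot(v_j-v_{j+1})$ for all $\gamma$. Summing over $j$ gives $e(B)=\kappa\,\gamma\cdot(v_0-v_\ell)$, and we conclude by \eqref{eq:flip}.
\end{proof}

The eigenlines of $A$ cut the plane into four open sectors, each of which is preserved by $A$. Choose a direction $\gamma$ whose line misses the sector that contains $v_0$ and $Av_0$. Put $q_0=|\gamma\cdot v_0|$ and $q_1=|\gamma\cdot Av_0|$. As $\gamma\cdot v_0$ and $\gamma\cdot Av_0$ have the same sign, Lemma~\ref{euler} gives
\begin{equation}\label{eq:max}
|e(B)|=q_0+q_1.
\end{equation}

\begin{lem}\label{bound}
For this $\gamma$, we have $|e(B)|\leq q_0+q_1-2$.
\end{lem}
\begin{proof}
We work in the exterior of $V_0$, whose boundary has the degeneracy slope. If $V\neq V_0$, then we extend $F_0$ and $F_\ell=\tau F_0$ across $V\setminus V_0$ by a convex annulus. This annulus has no boundary-parallel arc on $\bd V$, since such an arc would give a convex torus of slope $0$ inside $V$, contrary to Proposition~\ref{slope0}. So it has two spanning arcs, and one boundary-parallel arc on $\bd V_0$. Thus the extended $F_0$ has either two parallel essential arcs, or one essential arc and one boundary-parallel arc.

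Choose the product structure so that $F_0=\Sigma\times\{0\}$, with its essential dividing components straight. Use the angle as a coordinate on the universal cover of $\bd\Sigma$, and let $\widetilde A\colon\R\to\R$ be the lift of the action of $A$ that has fixed points. Then $\tau$ lifts to the map $(\alpha,t)\mapsto(\widetilde A\alpha+\pi,t+1)$. Label the lifted Legendrian divides in order by $\Z$, four to each full turn. As they have slope $-2$, they are isotopic to the vertical lines through the eigenrays. So the lift of $\tau$ increases their labels by $2$.

Let $H$ be the handlebody between $F_0$ and $F_\ell$, with its edges rounded. Write $i$ and $i'$ for the endpoints with label $i$ on $F_0$ and on $F_\ell$. The dividing set of $\bd H$ joins $i$ to $(i+\rho)'$, where $\rho=\pm1$. We claim that, for some angle $\theta$, it joins the end of an essential arc of $F_0$ at angle $\theta$ to the end of an essential arc of $F_\ell$ at angle $\widetilde A\theta$, while staying near $\bd\Sigma\times I$.

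(1) \emph{$F_0$ has two parallel essential arcs:} Label so that $0$ and $1$ are adjacent ends of these arcs, at angle $\theta$. Then $-2$ and $-1$ are at angle $\theta-\pi$, and so $0'$ and $1'$ are at angle $\widetilde A\theta$. Depending on $\rho$, either $0$ is joined to $1'$, or $1$ is joined to $0'$.

(2) \emph{$F_0$ has a boundary-parallel arc:} Label so that this arc joins $1$ to $2$. The essential arc has ends $-1$ and $0$, at angles $\theta-\pi$ and $\theta$. On $F_\ell$, the point $1'$ is then an end of the essential arc, at angle $\widetilde A\theta$, and the boundary-parallel arc joins $(-1)'$ to $0'$. If $\rho=1$, then $0$ is joined directly to $1'$. If $\rho=-1$, then the dividing set passes in turn through $0,\ (-1)',\ 0',\ 1,\ 2,\ 1'$.

This proves the claim. Let $\gamma_0\subset F_0$ and $\gamma_1\subset F_\ell$ be the boundary curves of $B$, which meet the dividing set in $2q_0$ and $2q_1$ points. Extend the dividing arc given by the claim along the two essential arcs until it first meets $\gamma_0$ and $\gamma_1$, and call the result $\delta$.

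The rays at angles $\theta$ and $\widetilde A\theta$ lie in one sector, as do all the rays between them, and the line of $\gamma$ misses this sector. So in $\R^2$ the two rays first meet the same lift of the curve $\gamma$, and cut off a triangle with no lattice point other than its apex. Hence $\delta$ leaves $\gamma_0$ and $\gamma_1$ on the same side of $B$, and is homotopic into $B$ relative to its endpoints. The band sum of $\gamma_0$ and $\gamma_1$ along $\delta$ is therefore null-homotopic in $H$, and so it bounds a disc $D\subset H$. This curve meets $\Gamma_{\bd H}$ in $2q_0+2q_1-2$ points. Making $D$ convex, we get $|e(D)|\leq q_0+q_1-2$ from \eqref{eq:disc}.

Finally, let $P\subset\bd H$ be the pair of pants bounded by $\gamma_0$, $\gamma_1$ and $\bd D$. Its dividing set consists of $\delta$, together with one arc from each other point of $(\gamma_0\cup\gamma_1)\cap\Gamma_{\bd H}$ to $\bd D$. Its regions are two hexagons of opposite signs, which meet along $\delta$, and $2q_i-2$ rectangles of alternating signs along each $\gamma_i$. So $e(P)=0$. The closed surface $B\cup P\cup D$ is null-homologous in the handlebody $H$, and hence $|e(B)|=|e(D)|$.
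\end{proof}

Lemma~\ref{bound} contradicts \eqref{eq:max}, which completes the proof of Proposition~\ref{at}.

\begin{remark}
For a monodromy of positive trace, \eqref{eq:flip} would read $v_\ell=Av_0$. The Euler number in \eqref{eq:max} would then be $|q_0-q_1|$, and there would be no contradiction. This is as it should be, since every non-trivial surgery on the figure-eight knot has a taut foliation.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
For $r$ near $x$, the manifold $Y_r$ is hyperbolic by Theorem~\ref{covers}. Suppose that it has a contact structure all of whose finite covers are tight, and choose a neighbourhood with slope in $(r,-2)$. By Proposition~\ref{below}, finitely many thickenings take it to a neighbourhood of slope $-2$. By Proposition~\ref{at}, two more take it to a neighbourhood of slope $0$. This contradicts Proposition~\ref{slope0}.
\end{proof}

\begin{thebibliography}{99}

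\bibitem{Bowden} J.~Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016).

\bibitem{Colin} V.~Colin, \emph{Une infinit\'e de structures de contact tendues sur les vari\'et\'es toro\"idales}, Comment. Math. Helv. 76 (2001).

\bibitem{Conway} J.~Conway, \emph{Contact surgeries on the Legendrian figure-eight knot}, arXiv:1610.03943.

\bibitem{CM} J.~Conway and H.~Min, \emph{Classification of tight contact structures on surgeries on the figure-eight knot}, Geom. Topol. 24 (2020).

\bibitem{ET} Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem{EH:knots} J.~Etnyre and K.~Honda, \emph{Knots and contact geometry I: torus knots and the figure eight knot}, J. Symplectic Geom. 1 (2001).

\bibitem{EH:nonexistence} J.~Etnyre and K.~Honda, \emph{On the nonexistence of tight contact structures}, Ann. of Math. 153 (2001).

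\bibitem{EV} J.~Etnyre and J.~Van Horn-Morris, \emph{Fibered transverse links and the Bennequin bound}, Int. Math. Res. Not. (2011).

\bibitem{FH} W.~Floyd and A.~Hatcher, \emph{Incompressible surfaces in punctured-torus bundles}, Topology Appl. 13 (1982).

\bibitem{Gabai} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem{Giroux} E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem{Hamilton} E.~Hamilton, \emph{Abelian subgroup separability of Haken 3-manifolds and closed hyperbolic $n$-orbifolds}, Proc. London Math. Soc. 83 (2001).

\bibitem{Hofer} H.~Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. 114 (1993).

\bibitem{Honda1} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

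\bibitem{Honda:gluing} K.~Honda, \emph{Gluing tight contact structures}, Duke Math. J. 115 (2002).

\bibitem{HKM:hyperbolic} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Tight contact structures on hyperbolic 3-manifolds}, J. Differential Geom. 64 (2003).

\bibitem{HKM:rv1} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem{HKM:rv2} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary II}, Geom. Topol. 12 (2008).

\bibitem{HKM:sutured} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{The contact invariant in sutured Floer homology}, Invent. Math. 176 (2009).

\bibitem{KT} A.~Kaloti and B.~Tosun, \emph{Hyperbolic 3-manifolds admitting no fillable contact structures}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{Kanda} Y.~Kanda, \emph{On the Thurston--Bennequin invariant of Legendrian knots and non-exactness of Bennequin's inequality}, Invent. Math. 133 (1998).

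\bibitem{KR} W.~Kazez and R.~Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).

\bibitem{LS} P.~Lisca and A.~Stipsicz, \emph{On the existence of tight contact structures on Seifert fibered 3-manifolds}, Duke Math. J. 148 (2009).

\bibitem{MN} H.~Min and I.~Nonino, \emph{Tight contact structures on a family of hyperbolic L-spaces}, arXiv:2311.14103.

\bibitem{Roberts} R.~Roberts, \emph{Taut foliations in punctured surface bundles II}, Proc. London Math. Soc. 83 (2001).

\bibitem{RSS} R.~Roberts, J.~Shareshian and M.~Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Thurston} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
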